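\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathscr{T}}
\renewcommand{\P}{\mathscr{P}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\ML}{\mathscr{ML}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
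\newcommand{\til}{\tilde}

\title[Equidistribution of holonomy map fibers]{Counting and equidistribution of holonomy map fibers of $\C P^1$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the complex projective structures on a closed surface of genus $g\ge2$ whose holonomy is a given non-elementary representation into $\SL$. Baba and Gupta proved that their conformal structures are dense in moduli space. We prove that the number of them in a Teichm\"uller ball of radius $R$ is asymptotic to an explicit positive multiple of $e^{(12g-12)R}$, and that they equidistribute in moduli space with respect to the Masur--Veech measure.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{complex projective structure} on a surface is an atlas of charts into $\hat\C$ whose coordinate changes are M\"obius transformations. It determines a conformal structure. Analytic continuation of a chart gives a \emph{developing map} from the universal cover to $\hat\C$, which is equivariant under a \emph{holonomy} representation into $\PSL$.

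Throughout, $S$ is closed and oriented, its genus $g$ is at least two, and $h=6g-6$. The space of marked projective structures on $S$, its Teichm\"uller space and its moduli space are related by forgetful maps
\[
\P\xrightarrow{\ p\ }\T\xrightarrow{\ \pi\ }\M .
\]
The \emph{holonomy fiber} $\P_\rho\subset\P$ of $\rho\colon\pi_1(S)\to\PSL$ consists of the structures with holonomy $\rho$. It is nonempty exactly when $\rho$ is non-elementary and lifts to $\SL$ (\cite{GKM}). The map $p$ embeds it as a discrete subset of $\T$ (see \cite[\S1]{BG}), and Hubbard \cite[p.~274]{Hu} asked for a description of this subset. Baba and Gupta \cite{BG} showed that its image in $\M$ is dense, extending Gupta's result for Fuchsian $\rho$ (\cite{Gu}). We determine how fast the fiber grows and how it is distributed.

Fix $X_0\in\T$. With $d$ the Teichm\"uller distance, put
\[
\P_\rho(R)=\{C\in\P_\rho : d(X_0,p(C))\le R\}.
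\]
Let $\mu$ be the Thurston measure on the space $\ML$ of measured laminations, normalized so that integral multiloops have density one. Almost every $L\in\ML$ has maximal support. If that support is realized by a $\rho$-equivariant pleated surface, let $\ell_\rho(L)$ be the length of $L$ on this surface. In all other cases put $\ell_\rho(L)=0$. For quasi-Fuchsian $\rho$, this agrees almost everywhere with the usual length function. Writing $\Ext$ for extremal length, define
\[
\B_\rho=\{L\in\ML : \Ext_{X_0}(L)\le \ell_\rho(L)\}.
\]
Finally, let $m$ be the Masur--Veech probability measure on the bundle $\Q\to\M$ of unit-area quadratic differentials, and let $m_\M$ be its image on $\M$.

\begin{thm}\label{t:main}
Suppose that $\rho$ is non-elementary and lifts to $\SL$. Then $0<\mu(\B_\rho)<\infty$, and as $R\to\infty$,
\[
\#\P_\rho(R)\ \sim\ \frac{\mu(\B_\rho)}{(2\pi)^{6g-6}}\;e^{(12g-12)R}.
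\]
Moreover, for every bounded continuous function $\Phi$ on $\M$,
\[
\frac1{\#\P_\rho(R)}\sum_{C\in\P_\rho(R)}\Phi(\pi p(C))\ \longrightarrow\ \int_\M\Phi\,dm_\M .
\]
\end{thm}

Since $m_\M$ has full support, every nonempty open subset of $\M$ receives a positive proportion of the fiber. This contains the theorem of \cite{BG}. The representation need not be discrete, faithful or generic, and the count includes the structures over the thin part of $\M$. For comparison, a ball of radius $R$ has volume of order $e^{(6g-6)R}$ (\cite{ABEM}), so the number of points of the fiber in it is of the order of the square of its volume.

We prove a finer statement in \emph{Thurston coordinates} $\P\cong\T\times\ML$. For $C\cong(\tau,L)$ write $L(C)=L$. Let $q(C)\in\Q$ be the unit-area quadratic differential on $p(C)$ whose horizontal foliation is a multiple of $L$. We ignore the structure with $L=0$, of which $\P_\rho$ contains at most one. A \emph{cone} is a subset of $\ML$ invariant under positive scaling.

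\begin{thm}\label{t:fine}
Let $\rho$ be as above. For every Borel cone $Z$ with $\mu(\partial Z)=0$ and every bounded continuous function $\Phi$ on $\Q$,
\[
\lim_{R\to\infty}\ e^{-2hR}\sum_{\substack{C\in\P_\rho(R)\\ L(C)\in Z}}\Phi(q(C))
=\frac{\mu(\B_\rho\cap Z)}{(2\pi)^{h}}\int_\Q\Phi\,dm .
\]
\end{thm}

Theorem \ref{t:main} follows by taking $Z=\ML$; the bounds on $\mu(\B_\rho)$ are proved in \S\ref{s:upper}. We obtain no error term. We also do not decide whether $\ell_\rho>0$ almost everywhere for every $\rho$, and the proof does not need this.

For Fuchsian $\rho$, Goldman \cite{Go} identified $\P_\rho$ with the lattice of $2\pi$-weighted multiloops. For general $\rho$, the closest earlier work is that of Baba \cite[Theorems A--C]{Ba1}. He showed that two structures in $\P_\rho$ with nearly parallel laminations are related by grafting, with constants that are uniform while the pleated surfaces stay in a compact part of $\M$. The idea of comparing projective structures branch by branch along a nearly straight traintrack comes from there and from \cite{BG}. To count, we need a comparison that holds at an explicit scale on all pleated surfaces, including very thin ones. This is the main new ingredient (Theorem \ref{t:rigid}).

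The arguments of \cite{Gu,BG,Ba2} compare grafting rays with Teichm\"uller rays through explicit quasiconformal maps. We instead estimate extremal lengths with the Thurston metric, as Tanigawa \cite{Ta} did. The use of mixing for counting goes back to Margulis, and was carried out in Teichm\"uller space in \cite{ABEM}.

\medskip
\noindent\textbf{Outline of the proof of Theorem \ref{t:fine}.}
Put $K=e^{2R}$. For $C\cong(\tau,L)\in\P_\rho(R)$, we split a fixed traintrack along $L$ to a depth comparable to $K$. The resulting traintrack is thin on $\tau$, and approximate weights on it determine $C$ (\S\ref{s:tracks}). So each $C$ accounts for its own region of definite measure in $\ML$, which gives an upper bound in every cone (\S\ref{s:upper}). Near a generic realized lamination, we deform $\rho$ to a Fuchsian representation and find that the fiber is close to a translated lattice (\S\ref{s:lattice}). Extremal length estimates then locate the conformal structures, and mixing shows that they equidistribute (\S\ref{s:conformal}). The upper bound disposes of the remaining directions.

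\section{Preliminaries}

From now on $\rho$ and $X_0$ are fixed, $R\ge0$ and $K=e^{2R}$. Unless stated otherwise, constants in $O(\cdot)$ and $\lesssim$ depend only on $\rho$, $X_0$ and auxiliary choices made once and for all. A tilde denotes the lift to the universal cover. We identify points of $\T$ with hyperbolic metrics, and measured laminations with measured foliations.

\subsection{Teichm\"uller metric and extremal length}

For a conformal metric $\sigma$ on $X$ and a loop $\alpha$, let $\ell_\sigma(\alpha)$ be the infimal length in the homotopy class of $\alpha$. We use
\begin{gather}
\ell_\sigma(\alpha)^2\le\Ext_X(\alpha)\Area(\sigma),\label{e:ext}\\
e^{2d(X,Y)}=\max_{G\ne0}\frac{\Ext_X(G)}{\Ext_Y(G)},\qquad
\Ext_X(F)=\max_{G\ne0}\frac{i(F,G)^2}{\Ext_X(G)}.\label{e:kerck}
\end{gather}
See \cite{Ke,GM}. For $F\neq0$, the last maximum is attained exactly at the multiples of the horizontal foliation of the differential on $X$ with vertical foliation $F$ (\cite[Theorem 5.1]{GM}).

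A filling pair $F,L$ is the pair of vertical and horizontal foliations of a unique marked quadratic differential, of area $i(F,L)$. Let $q(F,L)\in\Q$ be its unit-area rescaling. Let $q_X(L)\in\Q$ be the unit-area differential on $X$ with horizontal foliation proportional to $L$. Both depend continuously on their arguments (\cite{HM,GM}).

\begin{lem}\label{l:mix}
Let $U,E\subset\ML$ have finite positive measure, and suppose that every pair in $U\times E$ fills. For every bounded Borel function $\Phi$ on $\Q$, the mean of $\Phi(q(F,KL))$ over $U\times E$ tends to $\int\Phi\,dm$ as $K\to\infty$.
\end{lem}

\begin{proof}
The map $q$ sends $(\mu\times\mu)|_{U\times E}$ to a measure that is absolutely continuous with respect to $m$ (see \cite{Mi}). Replacing $L$ by $KL$ applies the Teichm\"uller flow for time $\frac12\log K$. This flow is mixing (\cite{Ma,Ve}).
\end{proof}

\begin{lem}\label{l:crit}
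Given a compact set $\KK\subset\Q$, a continuous function $\Phi$ on $\Q$ and $\ep>0$, there is $\eta>0$ with the following property. Suppose that $F,L'$ fill and $q(F,L')\in\KK$, and that $X\in\T$ and $L\in\ML$ satisfy
\begin{equation}\label{e:crit}
\begin{gathered}
\max\{\Ext_X(F),\Ext_X(L),\Ext_X(L')\}\le(1+\eta)\,i(F,L'),\\
i(F,L)\ge(1-\eta)\,i(F,L').
\end{gathered}
\end{equation}
Then $|\Phi(q_X(L))-\Phi(q(F,L'))|<\ep$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$, scaled so that $i(F,L')=1$. After applying mapping classes and passing to a subsequence, $(F,L')$ converges to a filling pair. By \eqref{e:kerck}, $\Ext_X(G)\gtrsim (i(F,G)+i(L',G))^2$ for all $G$, so $X$ stays bounded in $\T$. Hence $X$ and $L$ subconverge too. In the limit, the three extremal lengths equal $1$, and both $L$ and $L'$ attain the last maximum in \eqref{e:kerck}. Thus $L=L'$ and $q_X(L)=q(F,L')$, a contradiction.
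\end{proof}

\subsection{Laminations and traintracks}\label{s:lam}

We refer to \cite{CEG,PH} for this material. Almost every $L\in\ML$ is uniquely ergodic and has maximal support $|L|$ (\cite{Ma}). A maximal support is always minimal. Let $\Lambda$ be the Hausdorff closure of the set of maximal supports. It is a compact set of maximal laminations, and every $|L|$ is contained in one of them.

A \emph{fat traintrack} is a union of rectangles, its \emph{branches}, foliated by vertical \emph{ties}. Ours are trivalent with blunt cusps. Thus a \emph{switch} is a vertical edge of one branch, made up of vertical edges of two other branches and a cusp edge between them. A traintrack \emph{fully carries} a maximal lamination $\lam$ if, after an isotopy, $\lam$ lies in it, is transverse to the ties and meets all of them, and each complementary triangle of $\lam$ contains exactly one complementary region of the traintrack. These regions are hexagons.

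Each $\lam\in\Lambda$ is fully carried by a nearly straight traintrack on $X_0$ (see \cite[\S3]{BG}), and so are all nearby laminations. Fix finitely many such traintracks that suffice for all of $\Lambda$. The letter $T$ always denotes one of them. Trainpaths in $\til T$ are uniform quasigeodesics.

Let $W$ be the space of real weights on $T$ satisfying the switch conditions, with the sup norm, and let $W_\Z$ be the lattice of integral weights. The positive weights form an open cone in $\ML$, on which $\mu$ is the Lebesgue measure giving $W_\Z$ covolume one. The same holds for recurrent maximal splittings of $T$. Intersection numbers are Lipschitz in these coordinates (\cite{Re,LS}): for positive weights $L,L'$ on $T$,
\begin{equation}\label{e:lip}
|i(L,G)-i(L',G)|\lesssim |L-L'|\,\ell_{X_0}(G)\qquad(G\in\ML).
\end{equation}

Suppose that $T$ fully carries $\lam$. A spike of $\lam$ enters $T$ at each cusp. Slit $T$ along each spike through $N\geq1$ branches and a short way into the next branch, these last amounts being distinct and fixed in advance. Call the resulting traintrack $T_N(\lam)$.

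\begin{lem}\label{l:split}
Let $\lam\in\Lambda$ and $T_N=T_N(\lam)$.
\begin{enumerate}
\item $T_N$ is trivalent and recurrent, and fully carries $\lam$. Its branches run over $O(N)$ branches of $T$ in total.
\item Two bi-infinite trainpaths of $\til T_N$ through a common tie run over the same $N-1$ branches of $\til T$ on either side of it.
\item If $T_N$ fully carries $\lam'$, then $T_N(\lam')=T_N$.
\end{enumerate}
\end{lem}

\begin{proof}
Passing a slit through one more branch adds one to the total in (1). Supports close to $\lam$ are fully carried by $T_N$, which gives recurrence. If the two paths in (2) parted earlier at a cusp of $\til T$, the slit from that cusp would run back between them and separate them at the given tie. In (3), the spikes of $\lam'$ contain the same slits, in the same order.
\end{proof}

\subsection{Pleated surfaces}

We say that $\rho$ \emph{realizes} a maximal lamination $\lam$ if there are $\tau\in\T$ and a $\rho$-equivariant map $\beta\colon\til\tau\to\H^3$ which preserves lengths of paths and is isometric on each leaf and each complementary triangle of $\til\lam$. The \emph{pleated surface} $(\tau,\beta)$ is then determined by $\rho$ and $\lam$ (\cite{Bo}).

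\begin{thm}[{\cite[Theorem D]{Bo}, \cite{MMMZ}}]\label{t:bon}
Suppose that $\rho$ lifts to $\SL$ and realizes $\lam$ with metric $\tau$. Then there is a path of representations $\rho_u$, $0\le u\le1$, all realizing $\lam$ with metric $\tau$, from the Fuchsian holonomy $\rho_0$ of $\tau$ to $\rho_1=\rho$.
\end{thm}

Indeed, the conjugacy classes realizing $\lam$ are parametrized by the metric and the bending cocycle. The bending cocycles form two tori, one for each component of the representation space, and the liftable representations correspond to the torus through $0$.

\begin{lem}\label{l:straight}
Let $(\tau,\beta)$ realize $\lam$. Let $l'$ be a geodesic in $\til\tau$ each of whose unit tangent vectors is within $\ep$ of a vector tangent to $\til\lam$. If $\ep$ is below an absolute constant, then $\beta|_{l'}$ is a $(2,1)$-quasigeodesic lying within $O(\ep)$ of a geodesic $l^*$. If $v$ is tangent to $\til\lam$ and $\ep$-close to a vector tangent to $l'$, then $\beta_*v$ is $O(\ep)$-close to a vector tangent to $l^*$. The constants are absolute.
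\end{lem}

\begin{proof}
Mark points on $l'$ at unit spacing. The images of three consecutive points are $O(\ep)$-close to three points at unit spacing on the image of a leaf. So the marked points map to the vertices of a broken geodesic with sides $1+O(\ep)$ and bending angles $O(\ep)$. Such a path is $O(\ep)$-close to a geodesic, in position and in direction.
\end{proof}

If $(\tau,\beta)$ is $\rho$-equivariant and realizes a lamination containing $|L|$, then
\begin{equation}\label{e:dom}
\ell_\tau(L)\lesssim\ell_{X_0}(L).
\end{equation}
To see this, approximate $L$ by weighted multiloops carried by thin neighborhoods of $|L|$. For each of their components $\gamma$, the translation length of $\rho(\gamma)$ is at least $\frac12\ell_\tau(\gamma)$ by the lemma, and it is $O(\ell_{X_0}(\gamma))$.

The next lemma is a variant of \cite[Theorem C]{Ba1} in which the representation may vary. The hypothesis does not depend on the choice of $\iota$, and it holds whenever $\varrho$ realizes $\lam$.

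\begin{lem}\label{l:cont}
Let $\lam$ be minimal and maximal, and let $\varrho$ be a representation into $\PSL$. Suppose that a $\varrho$-equivariant Lipschitz map $\iota\colon\til X_0\to\H^3$ sends the leaves of $\til\lam$ to uniform quasigeodesics.
\begin{enumerate}
\item $\varrho$ realizes $\lam$, say by $(\tau,\beta)$, and it realizes all nearby minimal maximal laminations.
\item If $\varrho_k\to\varrho$, $\lam_k\to\lam$, and $(\tau_k,\beta_k)$ is $\varrho_k$-equivariant and realizes $\lam_k$, then $(\tau_k,\beta_k)\to(\tau,\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with sequences as in (2), and choose $\varrho_k$-equivariant maps $\iota_k\to\iota$. By the local-to-global principle, $\iota_k$ sends the leaves $l$ of $\til\lam_k$ to uniform quasigeodesics for large $k$. So $\iota_k(l)$ is uniformly close to $\beta_k(l)$.

Take a short arc $I\subset\til X_0$ crossing $\til\lam$, with endpoints off $\til\lam$, and a point $z\in\iota(I)$. A gap of $I$ between leaves of $\til\lam_k$ crosses a spike at some depth $D\ge\log(1/|I|)-O(1)$. Only boundedly many gaps have depth in any given unit interval. The $\beta_k$-images of the two sides of this spike fellow travel for a distance comparable to $D$ on both sides of $z$. Hence, in a fixed ball about $z$, the image of the spike has width $O(e^{-cD})$ for some $c>0$. These widths sum to $O(|I|^c)$.

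On the first leaf crossing $I$, take the point of $\til\tau_k$ whose image is nearest to $z$, and follow the horocyclic foliation from it. The length of such an arc is the sum of the widths of the spikes that it crosses. So, if $I$ is short enough, the arc crosses all the leaves through $I$ within length $1$.

The first returns of $\lam_k$ to $I$ have bounded length on $X_0$, so they join translates of this arc by segments of bounded length in $\til\tau_k$. The resulting loops generate $\pi_1(S)$, and for large $k$ they do not depend on $k$. Thus $\tau_k$ is bounded in $\T$, with a base point mapped near $z$. By Arzel\`a--Ascoli, every subsequence subconverges to a $\varrho$-equivariant pleated surface realizing $\lam$. Uniqueness gives (2).

For existence, apply this with $\varrho_k=\varrho$ and maximal laminations $\lam_k\to\lam$ having finitely many leaves. Their closed leaves have loxodromic holonomy and their triangles have nondegenerate images, since all leaves go to quasigeodesics. So they are realized by the usual spinning construction (\cite[\S I.5.3]{CEG}). Finally, the hypothesis is an open condition on $\lam$, by the local-to-global principle.
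\end{proof}

In particular, $\{\ell_\rho>0\}$ is relatively open among the measured laminations with maximal support, and $\ell_\rho$ is continuous on it.

\subsection{Collapsing maps and the Thurston metric}

The following facts can be found in \cite{KT,KP,Du}. Let $C\cong(\tau,L)$ have developing map $f$ and conformal structure $X$. Bending $\til\tau$ along $L$ gives a map $\beta$, equivariant under the holonomy, which realizes every maximal lamination containing $|L|$.

The \emph{Thurston metric} $\sigma_C$ is a conformal metric on $X$, and the \emph{collapsing map} $\kappa\colon(C,\sigma_C)\to\tau$ is $1$-Lipschitz. It collapses a Euclidean cylinder onto each closed leaf of $L$ and is injective elsewhere. The lamination $L$ lifts to a measured lamination on $C$ without atoms, and the transverse measure of a path is at most its $\sigma_C$-length. The area of $\kappa^{-1}(E)$ is the hyperbolic area of $E$ plus the length of $L$ in $E$. Thus the total area is
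\[
a(C)=4\pi(g-1)+\ell_\tau(L).
\]
By \eqref{e:ext}, $\max\{\ell_\tau(G),i(L,G)\}^2\le a(C)\Ext_X(G)$ for all $G\in\ML$. With \eqref{e:kerck}, this gives
\begin{equation}\label{e:up}
\Ext_X(F)\le c^2a(C)\quad\text{whenever}\quad i(F,\cdot)\le c\max\{\ell_\tau(\cdot),\,i(L,\cdot)\}.
\end{equation}
In particular $\Ext_X(L)\le a(C)$. If $C\in\P_\rho(R)$, then \eqref{e:dom} yields
\[
\ell_{X_0}(L)^2\lesssim\Ext_{X_0}(L)\le Ka(C)\lesssim K(1+\ell_{X_0}(L)),
\]
and therefore
\begin{equation}\label{e:apriori}
\ell_{X_0}(L)\lesssim K,\qquad a(C)\lesssim K .
\end{equation}

Each $x\in\til C$ lies in a \emph{canonical disk} $D_x\subset\til C$, which $f$ embeds onto an open round disk. This disk is constant along each leaf and each complementary region of the lamination on $\til C$. A point of $D_x$ lies in $D_{x'}$ for all $x'$ near $x$. The circle $\partial f(D_x)$ bounds a \emph{support plane} $H_x$ through $\beta\kappa(x)$, which we co-orient towards $f(D_x)$. Its unit normal $\nu(x)$ at $\beta\kappa(x)$ points at $f(x)$.

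\begin{lem}\label{l:rot}
Let $k\subset\til\tau$ be a geodesic arc of length at most $\ep\le1$, transverse to a maximal lamination $\til\lam\supset|\til L|$ and meeting a leaf $l$ of it. Let $x,x'\in\kappa^{-1}(k)$ be separated by transverse measure $\theta$. Then $\nu(x')$ is within $O(\ep)$ of the vector obtained by rotating $\nu(x)$ through the angle $\theta$ about $\beta(l)$, in the direction of bending. The constant is absolute, and in particular independent of $\theta$.
\end{lem}

\begin{proof}
Suppose first that the measure lies on finitely many leaves, and take frames along them at the points where they cross $k$. Since the leaves are disjoint, consecutive frames in $\til\tau$ differ by an amount comparable to the distance between their base points. So the change of frame from $x$ to $x'$ is a product in which rotations about one fixed axis, of total angle $\theta$, alternate with elements whose distances from the identity sum to $O(\ep)$. Use a left-invariant metric on $\PSL$ that is also right-invariant under those rotations. Deleting the small factors one at a time, starting from the right, moves the product by $O(\ep)$ in total. The general case follows by approximation, as in \cite{EM}.
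\end{proof}

\section{Fat traintracks and projective structures}\label{s:tracks}

\subsection{Crossings along a leaf}

Fix a finite set $\Gamma$ of simple closed curves that fills $S$. The point of the next estimate is that it holds however thin $\tau$ is.

\begin{prop}\label{p:cross}
Let $C\cong(\tau,L)\in\P_\rho(R)$, and let $\lam\supset|L|$ be maximal. Let $l\subset\til\tau$ be a leaf of $\til\lam$, and let $o\in l$, $r\geq1$ and $\alpha\in\Gamma$. Then the number of geodesic lifts of $\alpha$ that cross $l$ and meet the ball $B(o,r)$ is $O_r(K)$.
\end{prop}

\begin{proof}
For every $\alpha'\in\Gamma$ and every conformal metric $\sigma$ on $p(C)$, \eqref{e:ext} and \eqref{e:kerck} give
\begin{equation}\label{e:LA}
\ell_\sigma(\alpha')^2\lesssim K\Area(\sigma).
\end{equation}
By \eqref{e:apriori}, $\ell_\tau(\alpha)\lesssim K$. Suppose that the injectivity radius at $o$ is bounded below in terms of $r$. Then $B(o,r+1)$ projects to $\tau$ with multiplicity $O_r(1)$, and each lift meeting $B(o,r)$ has length at least $2$ in $B(o,r+1)$. This proves the bound in that case.

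So we may assume that $B(o,r)$ lies in a lift $\til\A$ of the collar $\A=\{\ell\cosh y\le1\}$ of a closed geodesic $\gamma$ of length $\ell<1/10$. Here $(y,t)$ are Fermi coordinates about the lift $\til\gamma$. The metric is $dy^2+\ell^2\cosh^2y\,dt^2$, and $\gamma$ acts by $t\mapsto t+1$. We use $\kappa$ to regard $y$, $t$ and $\A$ as defined on $C$ or $\til C$ as well.

A simple complete geodesic meeting $\A$ crosses $\gamma$, spirals onto it, or equals it. Along a geodesic $a$ crossing $\til\gamma$, both coordinates are monotone, and the sine of the angle with the $y$-direction is at most $1/\cosh y$. Hence, where $|y|\ge1$,
\begin{equation}\label{e:clairaut}
d(\mathrm{arclength})\lesssim|dy|,\qquad |dt|\lesssim\frac{|dy|}{\ell\cosh y}.
\end{equation}
Let $a^\pm$ be the ideal endpoint of $a$ on the side $\pm y>0$, and put $\tw(a)=t(a^+)-t(a^-)$.

We may assume that $n=i(\alpha,\gamma)>0$, since otherwise at most one lift meets $\til\A$. The lifts of $\alpha$ meeting $\til\A$ form $n$ orbits under $\langle\gamma\rangle$. Let $a_1,\dots,a_n$ represent them. Put
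\[
w=i(L,\gamma),\qquad c=\min\{\max(\ell,w),\tfrac1{10}\},
\]
and define $y_0\ge0$ by $\ell\cosh y_0=c$. Then $\A_0=\{|y|\le y_0+2\}$ lies in $\A$. Define a conformal metric $\sigma\ge\sigma_C$ by
\[
\sigma=\frac{\sigma_C}{\max(c,\ell\cosh y)}\ \text{ on }\A,\qquad \sigma=\sigma_C\ \text{ elsewhere},
\]
where we are scaling length elements.

\medskip
\emph{(i) We have $\Area(\sigma)\lesssim K$ and $n/c\lesssim K$.}
If $c=1/10$, this follows from \eqref{e:apriori} and $n\le\ell_\tau(\alpha)$. So let $c=\max(\ell,w)$. Let $H$ be the infimal $\sigma_C$-length of a path crossing $\A_0$, so that $H\ge2(y_0+2)$. We claim that
\begin{equation}\label{e:cH}
\Area_{\sigma_C}(\A_0)\lesssim cH .
\end{equation}
The hyperbolic area of $\A_0$ is $O(c)$. By \eqref{e:clairaut}, the length of $L$ in $\{1\le|y|\le y_0+2\}$ is $O(wH)$. Its length in $\{|y|\le1\}$ is $O(w+\ell\omega)$, where $\omega$ is the supremum of the transverse measures of the segments $\{t=\mathrm{const},\,|y|\le1\}$.

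To bound $\omega$, take a path that nearly realizes $H$. It has a subpath crossing $\{|y|\le1\}$. Up to an arbitrarily small error, this subpath has transverse measure at most $H$ and makes at most $H/\ell$ turns. Each of the above segments is homotopic, with fixed endpoints, to the subpath together with arcs of the circles $y=\pm1$. One turn around such a circle has measure $w$. Geodesic arcs minimize transverse measure, so $\omega\le H+w(H/\ell+3)$. Hence $\ell\omega\lesssim cH$, which proves \eqref{e:cH}.

Now apply \eqref{e:LA} to the metric that equals $\sigma_C$ on $\A_0$ and vanishes elsewhere. It gives $i(\alpha,\gamma)^2H^2\lesssim KcH$, that is, $n^2H/c\lesssim K$. Thus both $n/c$ and $H/c$ are $O(K)$. On $\A\setminus\A_0$ we have $w\le\ell\cosh y$, so \eqref{e:clairaut} gives
\[
\Area(\sigma)\lesssim a(C)+\frac{cH}{c^2}+\int_{y_0}^\infty\frac{dy}{\ell\cosh y}\lesssim K+\frac Hc+\frac1c\lesssim K .
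\]

\medskip
\emph{(ii) An angular function.}
We construct a function $\vartheta\colon\til C\to\R$ that is $O(1)$-Lipschitz for $\sigma$ and equals $t-t_\pm$ on $\{\pm y\ge y_0+2\}$, for certain constants $t_\pm$. Note that $t$ is $1$-Lipschitz for $\sigma$ on $\{|y|\ge y_0\}$.

If $w\le\ell$, then $y_0=0$, and we take $\vartheta=t$ and $t_\pm=0$.

If $w>\ell$, then $\gamma$ is not a leaf of $\lam$. So every leaf meeting $\til\A$ crosses it, including $l$. Put $t_\pm=t(l^\pm)$. On $\til\A\subset\til C$, let $\theta$ be the signed transverse measure from a leaf lying over $l$, divided by $w$. Since $w\ge c$, the function $\theta$ is $O(1)$-Lipschitz for $\sigma$ on $\{|y|\le y_0+2\}$. Along each curve $y=\mathrm{const}$, both $\theta$ and $t$ are monotone and increase by $1$ per period. Along $l$, \eqref{e:clairaut} gives $|t-t_\pm|\lesssim1/c$ where $\pm y\ge y_0+1$. Therefore
\[
|\theta-(t-t_\pm)|\lesssim1/c\qquad\text{on }\{y_0+1\le\pm y\le y_0+2\}.
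\]
On these two strips $y$ is $O(c)$-Lipschitz for $\sigma$. So we may take $\vartheta=\theta$ on $\{|y|\le y_0+1\}$ and interpolate linearly in $y$ across the strips.

\medskip
\emph{(iii) The count.}
By (i) and \eqref{e:LA}, $\alpha$ is represented by a loop in $C$ of $\sigma$-length $O(K)$. Lift this loop to $\til C$. Let $\gamma_j$, $j\in\Z$, be the successive lifts of $\gamma$ that separate its ends; there are $n$ per period. Let $x_j$ be its first point over $\gamma_j$.

The half-plane beyond $\gamma_{j+1}$ contains the forward end and $\kappa(x_{j+1})$. It is disjoint from the collar of $\gamma_j$. It is also disjoint from its own translates along $\gamma_j$, so it has $t$-width at most $1$ in Fermi coordinates about $\gamma_j$. The same holds for the half-plane beyond $\gamma_{j-1}$. Thus the translate of $\vartheta$ associated with $\gamma_j$ changes, from one end of the lifted loop to the other, by at most $2$ plus a constant times the $\sigma$-length from $x_{j-1}$ to $x_{j+1}$. Summing over a period gives
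\begin{equation}\label{e:twist}
\sum_{j=1}^n|\tw(a_j)-(t_+-t_-)|\lesssim n+K\lesssim K .
\end{equation}

If $w>\ell$, then $t_+-t_-=\tw(l)$. Comparing endpoints shows that at most $|\tw(a_j)-\tw(l)|+1$ translates of $a_j$ cross $l$. If $w\le\ell$, then $c=\ell$ and $t$ varies by at most $2r/c$ on $B(o,r)$. So at most $|\tw(a_j)|+2r/c+1$ translates of $a_j$ meet the ball. In both cases, \eqref{e:twist} and (i) bound the total by $O_r(K)$.
\end{proof}

\subsection{Split traintracks are thin}

In the next statement, trainpaths through a switch are oriented consistently there.

\begin{prop}\label{p:thin}
For every small $\ep>0$ there is $A$ with the following property. Let $C\cong(\tau,L)\in\P_\rho(R)$, let $\lam\in\Lambda$ contain $|L|$ and be fully carried by $T$, and let $N\ge AK$. Then one can assign, equivariantly, a unit vector $v_s$ tangent to $\til\lam\subset\til\tau$ to each switch $s$ of $\til T_N(\lam)$, so that the following holds. If $l'\subset\til\tau$ is the geodesic determined by a bi-infinite trainpath through $s$, then
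\begin{enumerate}
\item $l'$ has a tangent vector within $\ep$ of $v_s$;
\item $\beta|_{l'}$ is a $(2,1)$-quasigeodesic, and the geodesic with the same endpoints has a tangent vector within $O(\ep)$ of $\beta_*v_s$, with an absolute constant.
\end{enumerate}
\end{prop}

\begin{proof}
Pick a leaf $l$ of $\til\lam$ through $s$. By Lemma \ref{l:split}(2), on $\til X_0$ all the geodesics in question fellow travel $l$ for a distance comparable to $N$ on both sides of $s$. Since $\Gamma$ fills, every sufficiently long geodesic segment on $X_0$ crosses a curve of $\Gamma$ at an angle bounded below. Choosing well separated crossings along $l$, we get pairwise disjoint lifts $a_{-J},\dots,a_J$ of curves of $\Gamma$, in this order, with $J\gtrsim N$. Each of them separates all the backward endpoints of these geodesics from all the forward endpoints.

These properties concern only endpoints, so they hold on $\til\tau$ too. Let $v_s$ be the tangent vector of $l$ at $o=l\cap a_0$. Given $r$, Proposition \ref{p:cross} shows that, for $A$ large, some $a_j$ with $j>0$ and some $a_j$ with $j<0$ miss $B(o,r)$. Seen from $o$, the forward endpoints then lie within an angle $O(e^{-r})$ of $v_s$, and the backward endpoints lie within such an angle of $-v_s$. This proves (1).

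Let $s,s'$ be consecutive switches along the trainpath. Some leaf of $\til\lam$ passes through both. This leaf and $l'$ are both close to $v_s$ and to $v_{s'}$, so they are $O(\ep)$-close in between. By equivariance, the vectors $v_s$ along the trainpath tend to the two ends of $l'$, so these segments cover $l'$. Now (2) follows from Lemma \ref{l:straight}.
\end{proof}

\subsection{Approximate weights determine the structure}

\begin{thm}\label{t:rigid}
There are $\ep>0$ and $A$ with the following property. For $i=1,2$, let $C_i\cong(\tau_i,L_i)\in\P_\rho(R)$, and let $\lam_i\in\Lambda$ contain $|L_i|$ and be fully carried by $T$. Suppose that $N\ge AK$, that $T_N(\lam_1)=T_N(\lam_2)$, and that the weights of $L_1$ and $L_2$ on this traintrack differ by at most $\ep$ on each branch. Then $C_1=C_2$.
\end{thm}

\begin{proof}
Take $A$ from Proposition \ref{p:thin}. All constants in this proof are absolute, and $\ep$ is small compared with them. Normalize the developing maps $f_i$ and the bending maps $\beta_i$ to be equivariant under $\rho$ itself. We construct equivariant continuous maps $\phi\colon\til S\to\til C_1$ and $\psi\colon\til S\to\til C_2$ with $f_1\phi=f_2\psi$.

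We use the following fact twice.
\begin{itemize}
\item[($*$)] Suppose that two geodesic segments in $\H^3$ have $O(\ep)$-close endpoints, and that each carries a parallel unit vector field. If the fields are $O(\ep)$-close at one end, then they are $O(\ep)$-close at the other.
\end{itemize}
This holds because the segments span two geodesic triangles of area $O(\ep)$.

\medskip
\emph{The map $\phi$.}
Write $T_N$ for the common traintrack. Each complementary hexagon $P$ of $\til T_N$ corresponds to a triangle $P^i$ of $\til\lam_i$. No side of $P^i$ covers a closed leaf, so we may regard $P^i$ as a subset of $\til C_i$ too.

For each switch $s$, choose equivariantly a geodesic arc $k_s\subset\til\tau_1$ of length $O(\ep)$, near $v_s$, that joins the two outermost leaves of $\til\lam_1$ through $s$. Put $\xi_s=(\beta_1)_*v_s$. Then
\begin{equation}\label{e:xi}
\text{if a leaf $l$ of $\til\lam_i$ passes through $s$, then $\beta_i(l)$ passes within $O(\ep)$ of $\xi_s$.}
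\end{equation}
For both values of $i$ this follows from Proposition \ref{p:thin}(2) for $C_1$. For $i=2$ we also use that equivariant maps are a bounded distance apart, so that $\beta_2(l)$ is the geodesic appearing there.

Let $\phi$ map each switch $s$ monotonically onto $\kappa_1^{-1}(k_s)$, taking its cusp edge onto the part in the corresponding triangle. Let it map each horizontal edge of a branch to the segment of the corresponding side of a triangle. Extend it over each hexagon $P$ inside the convex hull of $\phi(\partial P)$ in $P^1$.

For a branch $e$ between switches $s$ and $s'$, let $U_e$ be the convex hull of the parts of $k_s$ and $k_{s'}$ that lie between the outermost leaves through $e$. Extend $\phi$ over $e$ inside the simply connected set $\kappa_1^{-1}(U_e)$. We do not need $\phi$ to be injective.

\medskip
\emph{Support planes over a hexagon.}
At the three cusps of $P$, the arcs $k_s$ cross the three spikes of $P^1$, at depth at least $\log(1/\ep)-O(1)$. By \eqref{e:xi}, each side of $\beta_2(P^2)$ is $O(\ep)$-close to the corresponding side of $\beta_1(P^1)$ between two of these crossings. Hence the co-oriented planes of the two triangles are $O(\ep)$-close near the center of $\beta_1(P^1)$.

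By \eqref{e:xi} and convexity, all of $\beta_1\kappa_1\phi(P)$ lies within $O(\ep)$ of the plane of $\beta_2(P^2)$. Applying ($*$) along geodesics from the center, we obtain:
\begin{itemize}
\item[(a)] For $\zeta\in P$, the vector $\nu_1(\phi(\zeta))$ is $O(\ep)$-close to a unit normal of the support plane of $P^2$.
\end{itemize}

\medskip
\emph{Support planes over a branch.}
Let $e$ be a branch, and let $P$ be the hexagon along one of its horizontal edges. Let $l^i$ be the side of $P^i$ that passes through $e$. For a point $x\in\til C_i$ lying between the outermost leaves through $e$, let $\theta_i(x)$ be the transverse measure separating it from $P^i$.

Proposition \ref{p:thin} for $C_2$ gives an arc $k'\subset\til\tau_2$ of length $O(\ep)$ that joins the outermost leaves of $\til\lam_2$ through $e$. On the arc $J_e=\kappa_2^{-1}(k')$, the function $\theta_2$ increases continuously from $0$ to the weight $L_2(e)$. On $\phi(e)$, the function $\theta_1$ is continuous with values in $[0,L_1(e)]$. For $\zeta\in e$, put
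\[
J_e(\zeta)=\{x'\in J_e:\ |\theta_2(x')-\theta_1(\phi(\zeta))|\le5\ep\}.
\]
This is a nonempty connected set. We claim:
\begin{itemize}
\item[(b)] For $x'\in J_e(\zeta)$, the vector $\nu_1(\phi(\zeta))$ is $O(\ep)$-close to a unit normal of $H_{x'}$.
\end{itemize}

Put $x=\phi(\zeta)$ and $z=\beta_1\kappa_1(x)$. The point $\kappa_1(x)$ is within $O(\ep)$ of the segment of $l^1$ between $k_s$ and $k_{s'}$. So by \eqref{e:xi} and convexity, $z$ is within $O(\ep)$ of $\beta_i(l)$ for every leaf $l$ of $\til\lam_i$ through $e$, and these geodesics are nearly parallel there. For an angle $\theta$, let $\mathbf n_\theta$ be the parallel field along $\beta_2(l^2)$ obtained by rotating the normal of $\beta_2(P^2)$ through $\theta$. By Lemma \ref{l:rot} for $C_1$ and by (a), $\nu_1(x)$ is $O(\ep)$-close to $\mathbf n_{\theta_1(x)}$ near $z$.

Support planes and $\theta_2$ are constant on triangles, so we may assume that $x'$ lies over a leaf $l$. The normal of $H_{x'}$ is parallel along $\beta_2(l)$. By Lemma \ref{l:rot} for $C_2$, it is $O(\ep)$-close to $\mathbf n_{\theta_2(x')}$ near $\beta_2(k')$. By ($*$), the same holds near $z$. This proves (b).

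\medskip
\emph{The map $\psi$.}
If a unit vector is close to a unit normal of a co-oriented plane, then it points into the disk on the positive side of that plane. So (a) and (b) show that $f_1\phi(\zeta)\in f_2(D)$. Here $D$ is the canonical disk of $P^2$ if $\zeta\in P$, and $D=D_{x'}$ for any $x'\in J_e(\zeta)$ if $\zeta\in e$. Define
\[
\psi(\zeta)=(f_2|_D)^{-1}(f_1\phi(\zeta)).
\]
On a branch, this point is locally constant as a function of $x'$. Since $J_e(\zeta)$ is connected, it does not depend on $x'$. Choosing $x'$ with $|\theta_2(x')-\theta_1(\phi(\zeta))|\le\ep$, we can use one disk for all points near $\zeta$. Thus $\psi$ is continuous on each branch and on each hexagon.

The definitions agree on common edges, because there one disk is allowed by both. On a horizontal edge or a cusp edge, the disk of the adjacent triangle is allowed, since the weights differ by at most $\ep$. On a vertical edge shared by a small branch and a large one, start with a disk for the small branch for which $|\theta_2-\theta_1|\le\ep$. Passing to the large branch, and possibly measuring from the other side, changes $\theta_2-\theta_1$ by at most $3\ep$. Hence $\psi$ is well defined, continuous and equivariant.

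\medskip
\emph{Conclusion.}
The quotient
\[
Y=\{(x_1,x_2)\in\til C_1\times\til C_2: f_1(x_1)=f_2(x_2)\}/\pi_1(S)
\]
is a surface, and it maps to each $C_i$ by a local projective isomorphism. The pair $(\phi,\psi)$ induces a map from $S$ to a component $Y_0$ of $Y$, whose compositions with the two projections are homotopic to the markings. So $H_2(Y_0)\ne0$, and $Y_0$ is compact. The projections $Y_0\to C_i$ are therefore coverings. They are surjective on $\pi_1$, hence isomorphisms, and they identify the markings.
\end{proof}

\section{The proof of Theorem \ref{t:fine}}

\subsection{Step 1: An upper bound in every cone}\label{s:upper}

\begin{prop}\label{p:upper}
The set $\{\ell_\rho>0\}$ has positive measure. For every closed cone $Z$,
\[
\limsup_{R\to\infty}K^{-h}\,\#\{C\in\P_\rho(R):L(C)\in Z\}\ \lesssim\ \mu\{L\in Z:\ell_\rho(L)>0,\ \ell_{X_0}(L)\le1\},
\]
with a constant independent of $Z$.
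\end{prop}

\begin{proof}
Take $\ep$ and $A$ from Theorem \ref{t:rigid}, and put $N=\lceil AK\rceil$. For each $C\in\P_\rho(R)$, choose $\lam\in\Lambda$ containing $|L(C)|$, and choose $T$ fully carrying $\lam$. Let $\Omega(C)\subset\ML$ consist of the laminations with maximal support that have the form $L(C)+v$, where $v$ is a system of weights on $T_N(\lam)$ satisfying the switch conditions, with all entries in $(0,\ep)$. These sets have four properties.
\begin{enumerate}
\item $\mu(\Omega(C))\gtrsim1$. Indeed, $T_N(\lam)$ is recurrent, maximal and trivalent, and such traintracks have only finitely many combinatorial types.
\item Distinct structures with the same $T$ have disjoint sets. If $L'\in\Omega(C_1)\cap\Omega(C_2)$, then both split traintracks equal $T_N(|L'|)$, by Lemma \ref{l:split}(3). So Theorem \ref{t:rigid} gives $C_1=C_2$.
\item Every $L'\in\Omega(C)$ has $\ell_\rho(L')>0$, by Proposition \ref{p:thin}(2) and Lemma \ref{l:cont}. It also has $\ell_{X_0}(L')\lesssim K$, by \eqref{e:apriori} and Lemma \ref{l:split}(1).
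\item The Hausdorff distance from $|L'|$ to $\lam$ tends to $0$ uniformly as $R\to\infty$, by Lemma \ref{l:split}(2).
\end{enumerate}
Since $\P_\rho$ is nonempty (\cite{GKM}), (1) and (3) prove the first assertion.

Let $\Lambda_Z\subset\Lambda$ be the closed set of laminations that contain the support of a nonzero element of $Z$. By (1)--(4) and homogeneity, for every $\eta>0$ the upper limit is at most a fixed multiple of
\[
\mu\{L':\ \ell_\rho(L')>0,\ \ell_{X_0}(L')\le1,\ |L'|\text{ is within $\eta$ of }\Lambda_Z\}.
\]
Let $\eta\to0$. Almost every $L'$ is uniquely ergodic, and for such $L'$ the condition $|L'|\in\Lambda_Z$ implies $L'\in Z$.
\end{proof}

It follows that $\mu(\B_\rho)>0$, since $\B_\rho$ contains an initial segment of every ray on which $\ell_\rho>0$. By \eqref{e:dom}, $\B_\rho$ is bounded, so its measure is finite.

\subsection{Step 2: The fiber near a generic realized lamination}\label{s:lattice}

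Let $\U$ be the set of uniquely ergodic $L_0$ with $\ell_\rho(L_0)>0$ such that the line $\R L_0$ is dense in the torus $W/W_\Z$, for each $T$ carrying $L_0$. By Kronecker's theorem, $\U$ has full measure in $\{\ell_\rho>0\}$.

Fix $L_0\in\U$ and a traintrack $T$ fully carrying $\lam_0=|L_0|$. Let $\tau_0$ be the metric with which $\rho$ realizes $\lam_0$. Cones about $L_0$ will be taken inside the positive weights on $T$. Since $\lam_0$ is maximal, if $L$ lies in a sufficiently small cone about $L_0$, then every lamination containing $|L|$ is Hausdorff close to $\lam_0$.

\begin{prop}\label{p:lattice}
For every $\delta\in(0,1)$ there are an open cone $V\ni L_0$, a vector $b\in W$ and a number $B$ with the following properties.
\begin{enumerate}
\item If $C\cong(\tau,L)\in\P_\rho$ and $L\in V$, then $d(\tau,\tau_0)<\delta$.
\item For each $M\in W_\Z$ such that $2\pi M\in V$ is at distance more than $B$ from $\partial V$, there is $C_M\in\P_\rho$ with $|L(C_M)-2\pi M-b|<\delta$.
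\item If $C\in\P_\rho$ and $L(C)\in V$ is at distance more than $2B$ from $\partial V$, then $C$ is one of the $C_M$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the path $\rho_u$ of Theorem \ref{t:bon}, with pleated surfaces $(\tau_0,\beta_u)$ realizing $\lam_0$. By Lemma \ref{l:cont}, $\beta_u$ is continuous in $u$. By the same lemma and compactness of $[0,1]$, the following holds if $V$ is small enough. Whenever $C\cong(\tau,L)$ has holonomy $\rho_u$ and $L\in V$, its pleated surface is as close as we wish to $(\tau_0,\beta_u)$. This gives (1).

Next we determine the weights of such an $L$ modulo $2\pi$. For a branch $e$, take a geodesic arc in $\til\tau_0$, with endpoints off $\til\lam_0$, that crosses exactly the leaves through a lift of $e$. It meets $\til\lam_0$ in a compact set of length zero. So, given a small $\eta>0$, we can cover this set by finitely many disjoint subarcs $k_j$ of total length less than $\eta$. We choose each $k_j$ to cross a leaf $l_j$ and to have its endpoints off $\til\lam_0$.

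Let $b_j(u)\in\R/2\pi\Z$ be the angle about $\beta_u(l_j)$ between the normals of $\beta_u$ at the two ends of $k_j$. It is continuous in $u$. Let $b_u(e)$ be a continuous real lift of $\sum_jb_j(u)$.

If $V$ is small enough, then $L(e)$ is the sum of the transverse measures of the $k_j$. Moreover, the normals of the pleated surface of $C$ at the ends of $k_j$ are within $|k_j|$ of those of $\beta_u$. Lemma \ref{l:rot} then gives
\[
L(e)\in b_u(e)+2\pi\Z+O(\eta),
\]
with an absolute constant. Consequently, along any continuous path of structures $C_u\cong(\tau_u,L_u)$ with holonomy $\rho_u$ and $L_u\in V$,
\begin{equation}\label{e:drift}
|L_u-L_{u'}-(b_u-b_{u'})|=O(\eta).
\end{equation}
Put $B=1+\max_{u,u'}|b_u-b_{u'}|$.

The holonomy map is a local homeomorphism (\cite{He}). So we can begin to lift the path $\rho_u$ to $\P$ from either end, and lifts are unique. Suppose that the initial lamination lies in $V$ at distance more than $B$ from $\partial V$. By \eqref{e:drift} and the first paragraph, the Thurston coordinates of the lift stay in a compact subset of $\T\times V$. The lift therefore extends over all of $[0,1]$.

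By Goldman's theorem \cite{Go}, the structures with holonomy $\rho_0$ are exactly those with coordinates $(\tau_0,2\pi M)$ for an integral multiloop $M$. Define $C_M$ to be the endpoint of the lift that starts at $(\tau_0,2\pi M)$, and put $b=L(C_{M_0})-2\pi M_0$ for one such $M_0$. For $\eta$ small, (2) follows from \eqref{e:drift}. Lifting the reversed path gives (3).
\end{proof}

The structures $C_M$ are distinct because $\delta<1$. Also, only finitely many $C\in\P_\rho$ have $L(C)$ in a given bounded subset of $V$, by (1) and because $\P_\rho$ is closed and discrete.

\subsection{Step 3: Locating the conformal structures}\label{s:conformal}

We keep $L_0$, $T$ and $\tau_0$ as above. Note that $i(L_0,G)=0$ only if $G$ is a multiple of $L_0$.

\begin{lem}\label{l:dist}
Let $C_k\cong(\tau_k,L_k)$, where $\tau_k\to\tau_0$ and $L_k/t_k\to L_0$ for some $t_k\to\infty$. Then
\[
e^{2d(X_0,p(C_k))}\ \sim\ \frac{\Ext_{X_0}(L_k)}{\ell_{\tau_0}(L_k)} .
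\]
\end{lem}

\begin{proof}
Put $X_k=p(C_k)$. We have $\Ext_{X_k}(L_k)\le a(C_k)\sim t_k\ell_{\tau_0}(L_0)$. So the lower bound follows from \eqref{e:kerck}.

Choose $G_k$ with $\Ext_{X_0}(G_k)=1$ and $\Ext_{X_k}(G_k)=e^{-2d(X_0,X_k)}$. Then
\[
\max\{\ell_{\tau_k}(G_k),\,i(L_k,G_k)\}^2\le a(C_k)\,e^{-2d(X_0,X_k)} .
\]
By the lower bound, the right side is bounded. Hence $i(L_k/t_k,G_k)\to0$, and so $G_k\to L_0/\Ext_{X_0}(L_0)^{1/2}$. Therefore
\[
e^{2d(X_0,X_k)}\le\frac{a(C_k)}{\ell_{\tau_k}(G_k)^2}\ \sim\ t_k\,\frac{\Ext_{X_0}(L_0)}{\ell_{\tau_0}(L_0)}\ \sim\ \frac{\Ext_{X_0}(L_k)}{\ell_{\tau_0}(L_k)}.\qedhere
\]
\end{proof}

Let $F_0$ be the horocyclic foliation of $\lam_0$ on $\tau_0$ (\cite{Th}). It satisfies
\[
i(F_0,\cdot)\le\ell_{\tau_0}(\cdot),\qquad i(F_0,L_0)=\ell_{\tau_0}(L_0).
\]
In particular $F_0$ and $L_0$ fill, and so do all nearby pairs.

\begin{lem}\label{l:cell}
Given $\eta>0$, apply Proposition \ref{p:lattice} with a sufficiently small $\delta$. Then there are a smaller open cone $V'\ni L_0$, a bounded neighborhood $U$ of $F_0$, and a bounded Borel fundamental domain $Q$ for $2\pi W_\Z$ with the following property. For all but finitely many $M$ with $L(C_M)\in V'$, the inequalities \eqref{e:crit} hold for
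\[
X=p(C_M),\qquad L=L(C_M),\qquad F\in U,\qquad L'\in Q_M:=2\pi M+b+Q .
\]
\end{lem}

\begin{proof}
In this proof the constants may depend on $L_0$, but not on $\delta$. Since $\R L_0$ is dense in $W/2\pi W_\Z$, there is $s_*\geq 1$ such that
\[
\{sL_0+v:\ |s|\le s_*,\ |v|\le\delta\}
\]
contains a Borel fundamental domain $Q$. Choose $V'$ so small that each of its elements has the form $t(L_0+v')$ with $|v'|\le\delta/s_*$.

Write $C_M\cong(\tau,L)$ with $L=t(L_0+v')$. Every $L'\in Q_M$ then satisfies
\[
|L'-(1+s/t)L|\le3\delta\qquad\text{for some }|s|\le s_* .
\]
For large $t$, \eqref{e:lip} gives $i(L',\cdot)\le(1+\delta)\,i(L,\cdot)+O(\delta)\,\ell_\tau(\cdot)$. If $U$ is small, then also $i(F,\cdot)\le(1+O(\delta))\,\ell_\tau(\cdot)$ for all $F\in U$. By \eqref{e:up}, the extremal lengths of $F$, $L$ and $L'$ on $X$ are all at most $(1+O(\delta))\,a(C_M)$.

Finally, if $U$ and $V'$ are small and $t$ is large, each of $a(C_M)$, $i(F,L)$ and $i(F,L')$ equals $(1+O(\delta))\,\ell_{\tau_0}(L)$.
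\end{proof}

For a cone $Z$, put
\[
\Sigma_R(Z)=(2\pi)^hK^{-h}\sum_{C\in\P_\rho(R),\ L(C)\in Z}\Phi(q(C)).
\]
We may assume that $|\Phi|\le1$.

\begin{prop}\label{p:local}
For every $L_0\in\U$ and $\ep>0$, there is an open cone $V'\ni L_0$ with the following property. If $Z$ is a Borel cone with $\mu(\partial Z)=0$ and $\bar Z\subset V'\cup\{0\}$, then
\[
\limsup_{R\to\infty}\Big|\Sigma_R(Z)-\mu(\B_\rho\cap Z)\int\Phi\,dm\Big|\le 10\,\ep\,\mu(\B_\rho\cap Z).
\]
\end{prop}

\begin{proof}
Choose a compact set $\KK\subset\Q$ with $m(\KK)>1-\ep$. Take $\eta$ from Lemma \ref{l:crit}, and then $V'$, $U$ and $Q$ from Lemma \ref{l:cell}. Put $E=\B_\rho\cap Z$.

By Proposition \ref{p:lattice}, all but finitely many structures in $\P_\rho$ with lamination in $Z$ have the form $C_M$. Let $E_R$ be the union of the cells $Q_M$ for which $C_M\in\P_\rho(R)$ and $L(C_M)\in Z$. The cells are disjoint and have measure $(2\pi)^h$. They have bounded diameter, and $Q_M$ is a bounded distance from $L(C_M)$.

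Take $\delta$ and $V'$ small. By Lemma \ref{l:dist}, for large $L=L(C_M)$ the ratio of $e^{2d(X_0,p(C_M))}$ to $\Ext_{X_0}(L)/\ell_{\tau_0}(L)$ is as close to $1$ as we wish. By Lemma \ref{l:cont}, so is $\ell_\rho/\ell_{\tau_0}$, almost everywhere on $V'$. The function $\Ext_{X_0}/\ell_{\tau_0}$ is continuous and homogeneous of degree one, and $\partial Z$ is null. We can therefore arrange that
\begin{equation}\label{e:symm}
\mu(E_R\,\triangle\,KE)\le(\ep\,\mu(E)+o(1))\,K^h .
\end{equation}
If $\mu(E)=0$, this already finishes the proof.

Apart from finitely many $M$, Lemmas \ref{l:cell} and \ref{l:crit} give
\[
|\Phi(q(C_M))-\Phi(q(F,L'))|\le\ep+2\cdot\mathbf 1_{\Q\setminus\KK}(q(F,L'))
\]
for all $F\in U$ and $L'\in Q_M\subset E_R$. Average this over $F\in U$, integrate over $L'\in E_R$, and divide by $K^h$. The terms $\Phi(q(C_M))$ contribute $\Sigma_R(Z)+o(1)$. In the other integrals, \eqref{e:symm} allows us to replace $E_R$ by $KE$. Lemma \ref{l:mix}, applied to $\Phi$ and to $\mathbf 1_{\Q\setminus\KK}$, now gives the estimate.
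\end{proof}

\subsubsection*{Completion of the proof of Theorem \ref{t:fine}}

Let $Z$ be a Borel cone with null boundary, and let $\ep>0$. Choose a compact subset of the projectivization of $\U$ whose cone contains all of $\{L:\ell_\rho(L)>0,\ \ell_{X_0}(L)\le1\}$ except a set of measure $\ep$. Cover it by finitely many open cones $V_1,\dots,V_k$ with null boundaries, each with projective closure inside a cone given by Proposition \ref{p:local}.

Apply that proposition to the disjoint cones
\[
Z_j=(Z\cap V_j)\setminus\bigcup_{i<j}V_i .
\]
The errors add up to at most $10\,\ep\,\mu(\B_\rho)$. The rest of $Z$ lies in the closed cone $Z_0=\ML\setminus\bigcup_jV_j$. By Proposition \ref{p:upper}, it contributes $O(\ep)$ to $\Sigma_R(Z)$ in the limit. Since $\B_\rho$ is bounded and $\ell_\rho>0$ on $\B_\rho\setminus\{0\}$, we also have $\mu(\B_\rho\cap Z_0)=O(\ep)$. Letting $\ep\to0$, we conclude that
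\[
\Sigma_R(Z)\longrightarrow\mu(\B_\rho\cap Z)\int\Phi\,dm .
\]
This proves Theorem \ref{t:fine}, and with it Theorem \ref{t:main}. \qed

\begin{thebibliography}{MMMZ}

\bibitem[ABEM]{ABEM} J.~Athreya, A.~Bufetov, A.~Eskin and M.~Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem[Ba1]{Ba1} S.~Baba, \emph{$2\pi$-grafting and complex projective structures, I}, Geom. Topol. 19 (2015); arXiv:1011.5051.

\bibitem[Ba2]{Ba2} S.~Baba, \emph{Intersection of holonomy varieties of $\C P^1$-structures}, arXiv:2502.11322.

\bibitem[BG]{BG} S.~Baba and S.~Gupta, \emph{Holonomy map fibers of $\C P^1$-structures in moduli space}, J. Topol. 8 (2015), 691--710; arXiv:1402.5445.

\bibitem[Bo]{Bo} F.~Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. (6) 5 (1996), 233--297.

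\bibitem[CEG]{CEG} R.~Canary, D.~Epstein and P.~Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111 (1987).

\bibitem[Du]{Du} D.~Dumas, \emph{Complex projective structures}, Handbook of Teichm\"uller theory, Vol.~II, EMS (2009).

\bibitem[EM]{EM} D.~Epstein and A.~Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111 (1987).

\bibitem[GKM]{GKM} D.~Gallo, M.~Kapovich and A.~Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000).

\bibitem[GM]{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[Go]{Go} W.~Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. 25 (1987), 297--326.

\bibitem[Gu]{Gu} S.~Gupta, \emph{Asymptoticity of grafting and Teichm\"uller rays}, Geom. Topol. 18 (2014); arXiv:1109.5365.

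\bibitem[He]{He} D.~Hejhal, \emph{Monodromy groups and linearly polymorphic functions}, Acta Math. 135 (1975).

\bibitem[Hu]{Hu} J.~Hubbard, \emph{The monodromy of projective structures}, Ann. of Math. Stud. 97 (1981).

\bibitem[HM]{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem[KT]{KT} Y.~Kamishima and S.~P.~Tan, \emph{Deformation spaces on geometric structures}, Adv. Stud. Pure Math. 20 (1992).

\bibitem[Ke]{Ke} S.~Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem[KP]{KP} R.~Kulkarni and U.~Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. 216 (1994).

\bibitem[LS]{LS} F.~Luo and R.~Stong, \emph{Measured lamination spaces on surfaces and geometric intersection numbers}, Topology Appl. 136 (2004).

\bibitem[MMMZ]{MMMZ} S.~Maloni, G.~Martone, F.~Mazzoli and T.~Zhang, \emph{Topology of the space of $d$-pleated surfaces}, arXiv:2508.04813.

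\bibitem[Ma]{Ma} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem[Mi]{Mi} M.~Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008).

\bibitem[PH]{PH} R.~Penner and J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Stud. 125 (1992).

\bibitem[Re]{Re} M.~Rees, \emph{An alternative approach to the ergodic theory of measured foliations on surfaces}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[Ta]{Ta} H.~Tanigawa, \emph{Grafting, harmonic maps and projective structures on surfaces}, J. Differential Geom. 47 (1997).

\bibitem[Th]{Th} W.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem[Ve]{Ve} W.~Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\end{thebibliography}

\end{document}
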